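\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\dd}{\text{d}}
\newcommand{\ee}{\text{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{{\cal E}}
\newcommand{\cK}{{\cal K}}
\newcommand{\bE}{{\bf E}}
\newcommand{\one}{{\bf 1}}
\newtheorem{theorem}{Theorem}

\begin{document}
\begin{center}
{\Large\bf Current large deviations in boundary driven lattice gases\\[8pt]
at arbitrary interaction strength}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf Abstract}\end{center}
We consider the boundary driven short range process of van Wijland and R\'acz, a non-gradient lattice gas with onsite repulsion and unbounded occupation numbers. Its current distribution was known to first order in the coupling. Starting from the master equation, we prove that the cumulant generating function of the current converges to the Bodineau--Derrida formula for every coupling, all reservoir densities and all values of the counting parameter. We then show that the limit has infinitely many first order dynamical phase transitions, for pair repulsion of strength $\eps\geq3$ and for triplet repulsion of any strength, however weak.

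\section{Introduction}

The number of particles that cross a diffusive conductor in a long time is one of the few nonequilibrium observables for which a general theory has been proposed. According to the additivity principle of Bodineau and Derrida \cite{BD}, its whole distribution follows from two transport coefficients, $D(\rho)$ and $\sigma(\rho)$, by optimizing over time independent density profiles.

Support for the principle is of two kinds. The first comes from microscopic calculations, notably for the symmetric exclusion process \cite{DDR}. Van Wijland and R\'acz \cite{vWR} went beyond solvable models: for a gas with onsite pair or triplet repulsion they found agreement with the principle to first order in the coupling $\eps$. The second comes from macroscopic fluctuation theory \cite{MFT}, where time independent profiles are known to be optimal if $D\sigma''\leq D'\sigma'$ \cite{BDGJL,SA}. Otherwise they can lose to travelling waves on a ring \cite{BDGJL,BD05}, and instabilities have been reported numerically in open systems \cite{SDA}. Additivity thus remains an assumption in current work \cite{JD}. The same theory predicts dynamical phase transitions when $\sigma$ has several extrema \cite{BKL,SDA,Shp}.

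Rigorous results cover part of this picture. Additivity has been proved for symmetric exclusion \cite{BDGJL}. The long time and large size limits have been exchanged for weakly asymmetric exclusion on a torus \cite{BGL}. For non-gradient gases, hydrodynamic large deviations are available on a torus and over finite macroscopic times \cite{BFG}. We know of no derivation of the long time current distribution of a boundary driven non-gradient gas at finite coupling.

We give such a derivation for the short range process of \cite{vWR}. Theorem \ref{T1} establishes the Bodineau--Derrida generating function for any repulsive polynomial interaction. There is no small parameter and no condition on the shape of $\sigma$. Neither local equilibrium nor fluctuating hydrodynamics is assumed, and the long time limit is taken first.

The physical consequence is that the expansion in $\eps$ misses a qualitative feature. Repulsion depresses the mobility near integer fillings, and the optimal profile jumps across each of these depressions as the current grows. Theorem \ref{T2} shows that infinitely many first order transitions result. For triplet repulsion this happens at every $\eps>0$, although the first order generating function of \cite{vWR} is analytic.

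The model is defined in Sec.~\ref{Model}. In Sec.~\ref{Prep} the generating function is written as a minimax, and Sec.~\ref{Mob} supplies a dual formula for the mobility. The current distribution is obtained in Sec.~\ref{Cur} and its singularities in Sec.~\ref{DPT}.

\section{The model}\label{Model}

\subsection{Onsite repulsion, hopping rates and boundary drive}

The sites $x=1,\dots,L-1$ carry occupation numbers $n_x\in\{0,1,2,\dots\}$. We write $N=\sum_xn_x$, and $e_x$ is the configuration with a single particle, at $x$. The onsite energy is
\begin{equation}\label{h}
h(n)=\sum_{p=2}^{P}\eps_p\,n(n-1)\cdots(n-p+1),\qquad \eps_p\geq0,\quad\eps_P>0 .
\end{equation}
Pair repulsion has only $\eps_2=\eps$, and triplet repulsion only $\eps_3=\eps$. Set
\[
d(k)=h(k+1)-h(k),\qquad a(k)=\ee^{-d(k)/2},\qquad g(k)=k\,\ee^{d(k-1)},\quad g(0)=0 .
\]
On the nonnegative integers $d$ is nondecreasing and convex, and $d(0)=0$. Hence $a\leq1$ and $g(k+1)-g(k)\geq1$. Choose $d_*>0$ and $j_*\geq1$ such that $d(j)\geq d_*j$ for $j\geq j_*$. By convexity,
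\begin{equation}\label{conv}
d(j)-d(k)\geq d_*(j-k)\qquad\text{for }j\geq\max(k,j_*).
\end{equation}

A particle hops from $x$ to a neighbor $y$ at rate $n_x\ee^{-\Delta E/2}$, where $\Delta E$ is the change in energy. This rate equals $g(n_x)a(n_x-1)a(n_y)$. At site $1$ particles are injected at rate $\alpha a(n_1)$ and removed at rate $\gamma g(n_1)a(n_1-1)$. At site $L-1$ the constants $\alpha,\gamma$ are replaced by $\delta,\beta$. All four are positive. This is the short range process of \cite{vWR}. It does not explode, because the injection rates are bounded. The reservoir fugacities are $\zeta_0=\alpha/\gamma$ and $\zeta_1=\delta/\beta$.

\subsection{Equilibrium distribution and mobility}

Let $\pi(k)=\ee^{-h(k)}/k!$, so that $\pi(k)=g(k+1)\pi(k+1)$, and let $\pi(n)=\prod_x\pi(n_x)$. The equilibrium law at fugacity $\zeta$ is the product of the normalized weights $\pi_\zeta(k)\propto\zeta^k\pi(k)$. Its averages are written $\langle\cdot\rangle$. All powers of $g$ and $1/a$ have finite averages, since $d$ has lower degree than $h$. Put
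\[
X=\tfrac12\ln\zeta,\qquad\rho=\langle n_0\rangle,\qquad
\chi=\langle n_0^2\rangle-\rho^2=\tfrac12\,\dd\rho/\dd X .
\]
We use $\zeta$, $X$ and $\rho$ interchangeably as the state variable. The reservoir values are $X_0,X_1$ and $\rho_0,\rho_1$.

A hop across the bond $b=(b,b+1)$ connects $m+e_b$ with $m+e_{b+1}$, where $m$ is the configuration of the other particles. In either direction, weight times rate equals $\pi(m)c_b(m)$, with $c_b(m)=a(m_b)a(m_{b+1})$. Note that
\begin{equation}\label{geo}
\pi(m)c_b(m)=\big[(m_b+1)\pi(m+e_b)\,(m_{b+1}+1)\pi(m+e_{b+1})\big]^{1/2}.
\end{equation}
We write $\nabla_bF(m)=F(m+e_{b+1})-F(m+e_b)$.

On the infinite lattice let $(\tau_xm)_y=m_{x+y}$ and $c=a(m_0)a(m_1)$. For a bounded local function $f$ let $\Gamma_f=\sum_x\nabla_0(f\circ\tau_x)$. The Green--Kubo mobility, in its variational form \cite{Spohn}, is
\begin{equation}\label{kappa}
\kappa=\inf_f\ \zeta\,\langle c\,(1+\Gamma_f)^2\rangle,\qquad\text{and}\qquad\sigma=2\kappa,\quad D=\kappa/\chi .
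\end{equation}
Telescoping gives $\langle\Gamma_f\rangle=0$. The Cauchy--Schwarz inequality and the choice $f=0$ then give
\begin{equation}\label{bounds}
\frac{\zeta}{\langle1/a\rangle^2}\leq\kappa\leq\zeta\langle a\rangle^2
=\Big(\sum_k\sqrt{(k+1)\pi_\zeta(k)\pi_\zeta(k+1)}\Big)^2\leq\rho .
\end{equation}
We set $\kappa=0$ at $\rho=0$.

\section{Preparing for the large size limit}\label{Prep}

Let $Q(t)$ be the net number of particles received from the left reservoir up to time $t$. Our object is
\begin{equation}\label{mu}
\mu_L(\lambda)=\lim_{t\to\infty}\frac1t\ln\mathbb{E}_n\,\ee^{\lambda Q(t)} .
\end{equation}
We shall see that the limit exists and does not depend on the initial configuration $n$. The natural variable is
\[
\theta=\lambda+X_0-X_1 .
\]
Constants $C$ may depend on $h$, $\lambda$ and the boundary rates, but not on $L$.

\subsection{From the master equation to a minimax}

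Let $\cal L$ be the generator, with injection and removal on the left weighted by $\ee^{\lambda}$ and $\ee^{-\lambda}$. Kill the process when $N$ exceeds $K$. Then $\cal L$ is a finite irreducible matrix, and its Perron eigenvalue $\mu^K$ is nondecreasing in $K$.

For functions $\psi\geq0$ and $U$ of the configuration, put $\psi_x(m)=\psi(m+e_x)$ and $U_x(m)=U(m+e_x)$ for $1\leq x\leq L-1$. The reservoirs are included by setting
\[
\psi_0=\sqrt{\zeta_0}\,\psi,\quad\psi_L=\sqrt{\zeta_1}\,\psi,\quad U_0=U,\quad U_L=U+\theta,
\]
with $c_0=\gamma a(m_1)$ and $c_{L-1}=\beta a(m_{L-1})$ on the two end bonds. For $0\leq b<L$ let $\nabla_b\psi=\psi_{b+1}-\psi_b$, and likewise for $U$. Define
\begin{align*}
\cE(\psi)&=\sum_b\cE_b,\qquad\cE_b=\sum_m\pi\,c_b\,(\nabla_b\psi)^2,\\
\cK(\psi,U)&=2\sum_{b,m}\pi\,c_b\,\psi_b\psi_{b+1}\,(\cosh\nabla_bU-1).
\end{align*}
Call $\psi$ admissible if it is positive for $N\leq K$, zero otherwise, and $\nu=\pi\psi^2$ is a probability. Let $F=\psi\ee^{V}$ and $G=\psi\ee^{-V}$, with $V=U-(\lambda+X_0)N$. Pairing each transition with its reverse gives
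\begin{equation}\label{GLF}
\sum_n\pi\,G\,{\cal L}F=\cK(\psi,U)-\cE(\psi).
\end{equation}
Indeed, the pair $(b,m)$ contributes $-\pi c_b(G_{b+1}-G_b)(F_{b+1}-F_b)$, where $F_0=\ee^{-\lambda}F$, $G_0=\zeta_0\ee^\lambda G$, $F_L=F$ and $G_L=\zeta_1G$.

For any admissible $\psi$ we can choose $U$ so that $F$ is the right Perron vector, and (\ref{GLF}) then equals $\mu^K$. If moreover $\pi G$ is the left Perron vector, this $U$ is a critical point of the convex function $\cK(\psi,\cdot)$. Hence
\begin{equation}\label{minimax}
\mu^K=\max_\psi\ \inf_U\ \big[\cK(\psi,U)-\cE(\psi)\big].
\end{equation}
This is a form of the Donsker--Varadhan formula \cite{DV}. It is even in $\theta$, which is the Gallavotti--Cohen symmetry. From now on $\theta\geq0$.

By (\ref{geo}), on a bulk bond and for any $k\geq0$,
\begin{equation}\label{act}
\sum_m\pi\,c_b\,\psi_b\psi_{b+1}\one_{m_b\geq k}\leq\big[\nu(n_b\one_{n_b>k})\,\nu(n_{b+1})\big]^{1/2},
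\end{equation}
and the same holds with the two sites exchanged. On the end bonds the sums $\sum_m\pi c_b\psi_b\psi_{b+1}$ are at most $C\nu(n_1)^{1/2}$ and $C\nu(n_{L-1})^{1/2}$.

\subsection{Two-site flows}

The hopping rates are neither bounded nor bounded away from zero. The following construction replaces such bounds. Given a function $W$, define $\varphi_W(j,k)$, with $l=j+k+1$, by
\[
\pi(j)\pi(k)\,\varphi_W(j,k)=\sum_{i=j+1}^{l}\pi(i)\pi(l-i)\,[W(i)-W(l-i)] .
\]
The summand is odd under $i\to l-i$, so $\varphi_W$ is symmetric. Summation by parts at fixed $n_b+n_{b+1}$ gives
\begin{equation}\label{flow}
\sum_m\pi\,\varphi_W(m_b,m_{b+1})\nabla_bF=\sum_n\pi\,F\,[W(n_{b+1})-W(n_b)] .
\end{equation}
Write $\varphi$ for the case $W(i)=i$. For $j\geq k$,
\[
\varphi(j,k)=\frac1{g(j+1)}\sum_{r=0}^k(1+j-k+2r)\prod_{q=1}^r\frac{g(k+1-q)}{g(j+1+q)} .
\]
If also $j\geq j_*$, each factor of the product is at most $\ee^{-2d_*}$ by (\ref{conv}). With $A_*=\sum_{r\geq0}(1+2r)\ee^{-2d_*r}$ we obtain, for $j\geq\max(k,j_*)$,
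\begin{equation}\label{phi}
0\leq\varphi(j,k)\leq A_*\frac{1+j-k}{g(j+1)},\qquad g(j+1)\,a(j)a(k)\geq(j+1)\,\ee^{d_*(j-k)/2}.
\end{equation}
Only finitely many pairs with $j\geq k$ are left out. Hence, for all $j,k$ and with $c=a(j)a(k)$,
\begin{equation}\label{phi2}
\varphi\leq Cc,\qquad(j+k+1)\,\frac{\varphi^2}{c}\,\big[g(j+1)+g(k+1)\big]\leq C .
\end{equation}
We draw two consequences for admissible $\psi$.

The first is a moment bound. For $W(i)=i^{3/2}$ one has $|\varphi_W|\leq\frac32\sqrt{j+k+1}\,\varphi$. Take $F=\psi^2$ in (\ref{flow}) and use $\pi(m)\psi_b^2=g(m_b+1)\nu(m+e_b)$. Cauchy--Schwarz and (\ref{phi2}) give
\[
|\nu(n_{b+1}^{3/2})-\nu(n_b^{3/2})|\leq C\sqrt{\cE_b}.
\]
At the left end,
\[
\nu\big(n_1\ee^{d(n_1-1)/2}\big)=\sum_m\pi\,a(m_1)\psi_1^2\leq2\zeta_0+2\cE_0/\gamma,
\]
which controls $\nu(n_1^3)$. Summing over bonds,
\begin{equation}\label{mom}
\max_x\nu(n_x^{3/2})\leq C\big(1+\sqrt{L\cE}\big).
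\end{equation}

The second concerns the exchange $S_{xy}$ of $n_x$ and $n_y$. A bond occupied by $(i,l-i)$, with $2i>l$, is exchanged in $2i-l$ hops. Apply Cauchy--Schwarz along these hops and sum with weight $\pi$. The hop with $(m_b,m_{b+1})=(j,k)$ receives the total weight $\pi(j)\pi(k)\varphi(j,k)$. Since $\varphi\leq Cc$, we get $\|\psi\circ S_{b,b+1}-\psi\|^2\leq C\cE_b$ in $L^2(\pi)$. Now $S_{xy}$ is a product of adjacent exchanges, each an isometry, and each bond is used at most twice. Therefore
\begin{equation}\label{swap}
\sum_n|\nu(S_{xy}n)-\nu(n)|\leq2\|\psi\circ S_{xy}-\psi\|\leq C\sqrt{|x-y|\,\cE}.
\end{equation}

\subsection{Removing the cutoff}

We check that $\mu_L=\sup_K\mu^K<\infty$. Here $L$ is fixed. By Perron--Frobenius, the lower limit in (\ref{mu}) is at least $\sup_K\mu^K$.

Let $\pi G^K$ be the left Perron vector, with $\sum\pi(G^K)^2=1$. Use (\ref{GLF}) with $F=G=G^K$, so that only the end bonds contribute to $\cK$. By (\ref{mom}),
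\[
\mu^K\leq-\cE(G^K)+C\big(1+\sqrt{L\cE(G^K)}\big).
\]
Thus $\mu^K$, $\cE(G^K)$ and the mean of $N$ under $\pi(G^K)^2$ are bounded in $K$. Consequently the maximum of $G^K$ over a fixed finite set stays away from zero. The eigenvalue equation propagates this bound along any fixed sequence of transitions, so $\liminf_KG^K(n)>0$ for every $n$. Finally,
\[
\pi(n)G^K(n)\,\mathbb{E}_n\big[\ee^{\lambda Q(t)};\ N\leq K\text{ up to time }t\big]\leq\ee^{\mu^Kt}\sum\pi G^K\leq\ee^{\mu^Kt}\Big(\sum\pi\Big)^{1/2}.
\]
Letting $K\to\infty$ and then $t\to\infty$ proves the claim.

\section{Mobility of the short range process}\label{Mob}

Formula (\ref{kappa}) bounds $\kappa$ from above by trial functions. We also need matching lower bounds by trial flows. They rest on the characterization of closed forms introduced by Varadhan \cite{Var,KL}; see \cite{BS} for a general version. Because our rates degenerate, we give a proof. The localization by conditional expectations in its last step follows \cite{Var,GGM}. In this section the lattice is infinite and $\zeta$ is fixed.

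\subsection{Closed forms}\label{closed}

A form is a function $\omega$ with $\|\omega\|^2=\langle c\,\omega^2\rangle<\infty$. It is integrable because $\langle1/c\rangle<\infty$. Write $\omega_b=\omega\circ\tau_b$. The form is closed if, for all $y\neq0$,
\begin{equation}\label{curl}
{\rm curl}_y\,\omega:=\omega_0(m+e_y)+\omega_y(m+e_1)-\omega_0(m+e_{y+1})-\omega_y(m+e_0)=0
\end{equation}
almost surely. For $y=0$ this holds trivially. Constants and the $\Gamma_f$ are closed. We show that {\em every closed form with $\langle\omega\rangle=0$ is a norm limit of forms $\Gamma_f$.}

\paragraph{A potential in a box.} Let $\Lambda=[-2\ell,2\ell]$, and let $\omega^\Lambda_b=\langle\omega_b|m_\Lambda\rangle$ for bonds in $\Lambda$. These functions satisfy (\ref{curl}) in $\Lambda$. Label the particles. Then $\omega^\Lambda$ lifts to a form on the box $\Lambda^N$ with zero circulation around every elementary square, so it has a potential. The potential is symmetric in the labels, since it is determined by its value when all particles sit at the left end. Hence $\omega^\Lambda_b=\nabla_bF$ for a function $F$ of $m_\Lambda$.

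Add to $F$ a function of the particle number $N$ in $\Lambda$, so that $0$ is a median of $F$ given $N$. Let $v$ be $F$ truncated to $[-\ell^{3/2},\ell^{3/2}]$.

\paragraph{The potential is small.} We use the inequality
\begin{equation}\label{gap}
\langle{\rm Var}(v|N)\rangle\leq\frac{\zeta}{2|\Lambda|}\sum_{x,y\in\Lambda}\big\langle[v(m+e_x)-v(m+e_y)]^2\big\rangle .
\end{equation}
It says that the zero range process with rates $g$ and uniformly chosen targets has spectral gap at least one. Such bounds are known \cite{BCDP,HS}, and here the proof is short. Two copies that differ in the position of one particle can be coupled so that this particle leaves $x$ at rate $g(m_x+1)-g(m_x)\geq1$. At rate one we send it to the same target in both copies. Lipschitz constants therefore decay at least like $\ee^{-t}$, which gives the gap.

The square in (\ref{gap}) is at most $\min(4\ell^3,\Sigma_{xy}^2)$, where $\Sigma_{xy}$ is the sum of $\omega_b^\Lambda$ between $x$ and $y$. By the $L^1$ ergodic theorem, $\langle|\Sigma_{xy}|\rangle=o(\ell)$ uniformly in $x,y$. Moreover
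\[
\Sigma_{xy}^2\leq Z_1Z_2,\qquad Z_1=\sum_b1/c_b,\qquad Z_2=\sum_bc_b(\omega_b^\Lambda)^2\leq\Big\langle\sum_bc_b\omega_b^2\Big|m_\Lambda\Big\rangle .
\]
The variables $Z_2/\ell$ are uniformly integrable. For $C$ large, a fourth moment estimate shows that $Z_1>C\ell$ has probability $O(\ell^{-2})$. This event contributes $O(\ell)$ to each term of (\ref{gap}). On its complement, $\Sigma_{xy}^2/\ell^2$ is uniformly integrable and tends to zero in probability. Each term is thus $o(\ell^2)$, uniformly.

A mean and a median differ by at most one standard deviation, so
\begin{equation}\label{small}
\langle v^2\rangle\leq2\langle{\rm Var}(v|N)\rangle=o(\ell^3).
\end{equation}
In particular $v(m)=F(m)$ with probability tending to one. The same holds at $m+e_x$, uniformly in $x$, because the law of $m+e_x$ has the square integrable density $g(m_x)/\zeta$. Since $|\nabla_bv|\leq|\omega_b^\Lambda|$, uniform integrability gives
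\begin{equation}\label{close}
\max_b\,\langle c_b(\nabla_bv-\omega_b^\Lambda)^2\rangle\to0 .
\end{equation}

\paragraph{Localization.} Let $E_p$ denote conditional expectation given the sites $[-p,p]$, and let $v_p=E_pv$. The increments $v_{p+1}-v_p$ are orthogonal. By (\ref{small}), some $p\in[\ell,2\ell)$ has $\langle(v_{p+1}-v_p)^2\rangle=o(\ell^2)$. For this $p$ consider
\[
\Gamma_{v_p}=\sum_{b=-p-1}^{p}(\nabla_bv_p)\circ\tau_{-b}.
\]
On the $2p$ inner bonds, $\nabla_bv_p=E_p\nabla_bv$. By (\ref{close}), Jensen's inequality and martingale convergence, their total contribution divided by $2p$ tends to $\omega$ in norm. On the bond $b=p$,
\[
\nabla_pv_p=E_p\nabla_pv-E_p\big[(v_{p+1}-v_p)\,(g(m_{p+1})/\zeta-1)\big].
\]
The first term has squared norm at most $\langle1/a\rangle\|\omega\|^2$. The second has norm $o(\ell)$, because $c\leq1$. The bond $b=-p-1$ is symmetric. Hence $\Gamma_{v_p}/2p\to\omega$, as claimed.

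\subsection{Dual formula}

Say that a function has finite support if it depends on finitely many sites and is nonzero for finitely many of their configurations. Let $f$ be such a function, whose sites include $0,1,y,y+1$, and put $(R_xf)(m)=g(m_x)f(m-e_x)$. Then
\[
\zeta\langle f\,{\rm curl}_y\,\omega\rangle=\langle\xi\,\omega\rangle,\qquad\xi=R_yf-R_{y+1}f+(R_1f-R_0f)\circ\tau_{-y}.
\]
We call linear combinations of such $\xi$ cycles. They do not depend on $\zeta$, and their annihilator is the space of closed forms.

Let $I$ satisfy $\langle I^2/c\rangle<\infty$ and $\langle I\,\Gamma_f\rangle=0$ for all $f$. Hilbert space duality and Sec.~\ref{closed} give
\[
\inf_\xi\Big\langle\frac{(I+\xi)^2}{c}\Big\rangle=\sup_{\omega\text{ closed}}\frac{\langle I\omega\rangle^2}{\|\omega\|^2}=\frac{\zeta\langle I\rangle^2}{\kappa}.
\]
One choice is $I=1$. Another is $I=\varphi(m_0,m_1)$: by (\ref{flow}), $\langle\varphi\,\Gamma_f\rangle$ telescopes to zero, and $\zeta\langle\varphi\rangle=\chi$. Therefore
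\begin{equation}\label{dual}
\frac1\kappa=\inf_\xi\frac1\zeta\Big\langle\frac{(1+\xi)^2}{c}\Big\rangle,\qquad
\frac{\chi^2}\kappa=\inf_\xi\ \zeta\Big\langle\frac{(\varphi+\xi)^2}{c}\Big\rangle .
\end{equation}
Both $\kappa$ and $1/\kappa$ are now infima of continuous functions of $\zeta$, so $\kappa$ is continuous. On a compact range of positive densities, finitely many trial functions achieve (\ref{kappa}) and (\ref{dual}) to any prescribed accuracy.

Cycles are used on the finite chain as follows. Let $\Phi(x,m)$ be bounded and vanish for $x$ near $0$ and $1$. Suppose it changes by $O(1/L)$ when $x$ changes by $1/L$ or a particle is added. The gradient of any function $F$ has zero circulation around the square (\ref{curl}) translated to site $x$. Multiply this identity by $\pi(m)\Phi(x/L,m)f(\tau_xm)$, sum, and collect the terms belonging to each hop:
\begin{equation}\label{cyc}
\sum_{b,m}\pi(m)\big[\Phi(b/L,m)\,\xi(\tau_bm)+O(1/L)\big]\nabla_bF(m)=0 .
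\end{equation}
The remainder does not depend on $F$. It is bounded by $1/L$ times a fixed function of $\tau_bm$ with finite support. The same identity holds when $\pi$ is replaced by a product measure with smoothly varying fugacity $\zeta(x/L)$; one then uses $\zeta\Phi$ as the multiplier.

\section{Integrated current distribution}\label{Cur}

\begin{theorem}\label{T1}
For every interaction (\ref{h}), all positive boundary rates and every real $\lambda$,
\begin{equation}\label{M}
\lim_{L\to\infty}L\mu_L(\lambda)=M(\theta):=\sup_{X(\cdot)}\left[\frac{\theta^2}{\int_0^1\dd x/\kappa(X)}-\int_0^1\kappa(X)X'^2\,\dd x\right],
\end{equation}
where the supremum is over $H^1$ profiles with $X(0)=X_0$ and $X(1)=X_1$.
\end{theorem}

Since $D\rho'=2\kappa X'$, a maximization over $q$ shows that this is the formula of Bodineau and Derrida,
\[
M=\sup_{q,\,\rho(\cdot)}\Big[\lambda q-\int_0^1\frac{(q+D(\rho)\rho')^2}{2\sigma(\rho)}\,\dd x\Big].
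\]
At weak coupling, both bounds on $\kappa$ in (\ref{bounds}) equal $\rho+O(\eps^2)$. Thus $\sigma=2\rho$ to first order, with $D=1+2\eps\rho$ for pairs and $D=1+6\eps\rho^2$ for triplets. These are the values found in \cite{vWR}.

\subsection{Geometry of the variational problem}\label{geom}

For $s>0$, equip the strip $[0,1]\times\mathbb{R}$ with the metric $\dd X^2+s^2\dd x^2/\kappa(X)$. Let $\Theta(s)$ be the distance from $(0,X_0)$ to $(1,X_1)$. This is related to the mechanical picture of optimal profiles in \cite{BD,Shp}. Curves of bounded length stay where $\kappa$ is bounded, so $\Theta(s)\to\infty$ as $s\to\infty$.

Suppose $\Theta(s)<\theta$. Take a curve of length $\ell<\theta$, with arc length $l$, and let $Z=\int\kappa\,\dd l$. Regard $X$ as a function of $Z^{-1}\int_0^l\kappa\,\dd l\in[0,1]$. For this profile the bracket in (\ref{M}) equals
\[
\frac{\theta^2Z}{\ell}-Z\int\dot X^2\dd l\geq Z\int(1-\dot X^2)\,\dd l\geq\Big(\int\sqrt{\kappa(1-\dot X^2)}\,\dd l\Big)^2=\Big(s\int|\dot x|\,\dd l\Big)^2 .
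\]
Hence $M(\theta)\geq s^2$.

Suppose instead $\Theta(s)\geq\theta$, and set
\begin{equation}\label{T}
T(x,X)=\min\big\{\theta,\ {\rm dist}\big((0,X_0),(x,X)\big)\big\}.
\end{equation}
Along any profile, $T$ goes from $0$ to $\theta$, and $(\dd T/\dd x)^2\leq X'^2+s^2/\kappa$. Since $\theta^2/\int\kappa^{-1}\leq\int\kappa\,(\dd T/\dd x)^2$, we get $M(\theta)\leq s^2$. So $M$ is finite. Being convex it is continuous, and
\begin{equation}\label{MTheta}
M(\Theta(s))=s^2 .
\end{equation}

The upper bound will use a single function $T$ for all profiles. Given a Lipschitz function $T(x,\rho)$ and a profile $\rho(\cdot)$, let $\bar T'(x)$ be the upper limit of
\[
\frac{|T(y_2,r_2)-T(y_1,r_1)|}{y_2-y_1}
\]
as both points tend to $(x,\rho(x))$, with $y_1<y_2$ and $(r_2-r_1)/(y_2-y_1)\to\rho'(x)$.

{\em For every $M'>M(\theta)$ there is a Lipschitz function $T$ on $[0,1]\times[0,\infty)$, equal to a constant for large $\rho$, with $T(0,\rho_0)=0$ and $T(1,\rho_1)=\theta$, such that}
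\begin{equation}\label{calib}
\int_{\rho>0}\kappa\,(\bar T'^2-X'^2)\,\dd x\leq M'
\end{equation}
{\em for all nonnegative $H^1$ profiles from $\rho_0$ to $\rho_1$.}

If $\theta\geq|X_1-X_0|$, the profile with constant $\kappa X'$ shows that $M\geq0$. Take $s^2=M'$. Then $\Theta(s)\geq\theta$, and (\ref{T}) has all the required properties. In particular it equals $\theta$ when $|X-X_0|\geq\theta$.

If $\theta<|X_1-X_0|$, let $\cal I$ be the interval between $X_0$ and $X_1$. Put $\vartheta=J/\sqrt{J^2+\kappa}$, with $J\geq0$ fixed by $\int_{\cal I}\vartheta\,\dd X=\theta$. Let $T$ depend on $X$ alone, rise from $0$ to $\theta$ across $\cal I$ with slope of modulus $\vartheta$, and be constant on either side. Every profile crosses $\cal I$. By Cauchy--Schwarz, the left side of (\ref{calib}) is at most
\[
-\int_{\rho>0}\kappa(1-\vartheta^2)X'^2\,\dd x\leq-\ell^2,\qquad\ell=\int_{\cal I}\frac{\kappa\,\dd X}{\sqrt{J^2+\kappa}} .
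\]
The monotone profile with $|X'|=\ell\sqrt{J^2+\kappa}/\kappa$ gives the value $-\ell^2$ in (\ref{M}). Hence $-\ell^2\leq M<M'$.

\subsection{Lower bound}\label{lower}

Since $\kappa$ is continuous, smooth profiles suffice in (\ref{M}). Fix one, and let $\bar\pi$ be the product measure with fugacities $\zeta(x/L)$. Define $\psi$ by
\[
\pi\psi^2=\bar\pi\,\frac{\ee^{2V}}{\bar\pi(\ee^{2V})},\qquad V(n)=\frac1L\sum_{x,i}\Phi_i(x/L)f_i(\tau_xn).
\]
Here the $f_i$ are finitely many bounded local functions, and the $\Phi_i$ are smooth with compact support in $(0,1)$. The function $V$ is bounded and has variance $O(1/L)$. So the factor multiplying $\bar\pi$ is bounded above and below, and tends to one in probability.

Uniformly in $m$ we have $\psi_b/\psi=\sqrt{\zeta(b/L)}+O(1/L)$ for $0\leq b\leq L$. On bulk bonds,
\[
L\,\nabla_b\psi/\psi=\sqrt\zeta\,\Big(X'+\sum_i\Phi_i\,\Gamma_{f_i}\circ\tau_b\Big)+O(1/L).
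\]
It follows that
\begin{equation}\label{low1}
L\cE(\psi)\to\int_0^1\zeta\,\Big\langle c\,\Big(X'+\sum_i\Phi_i\Gamma_{f_i}\Big)^2\Big\rangle\,\dd x .
\end{equation}

For every $U$ and $m$ we have $\sum_b\nabla_bU(m)=\theta$. Average this over $\bar\pi$ and add finitely many identities (\ref{cyc}), with smooth coefficients $\Psi_i(x)$. We obtain
\[
\sum_{b,m}I_b(m)\nabla_bU(m)=\theta,\qquad I_b=\bar\pi\Big[1+\sum_i\Psi_i(b/L)\,\xi_i\circ\tau_b+O(1/L)\Big].
\]
Since $2(\cosh y-1)\geq y^2$, Cauchy--Schwarz gives $\cK(\psi,U)\geq\theta^2/{\cal R}$, where
\begin{equation}\label{low2}
\frac{\cal R}L=\frac1L\sum_{b,m}\frac{I_b^2}{\pi c_b\psi_b\psi_{b+1}}\to\int_0^1\frac1\zeta\Big\langle\frac{(1+\sum_i\Psi_i\xi_i)^2}{c}\Big\rangle\,\dd x .
\end{equation}

To justify the sums and apply (\ref{minimax}), restrict $\psi$ to $N\leq K$ and normalize it. Keep only those squares, and those loops $m\to m+e_1\to\dots\to m+e_{L-1}\to m$, that lie in this set. As $K\to\infty$ at fixed $L$, the total weight of the loops tends to one, and $\cE$ and $\cal R$ converge to their untruncated values. Thus $\mu_L\geq\theta^2/{\cal R}-\cE(\psi)$.

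By (\ref{kappa}), (\ref{dual}) and a partition of unity in $x$, the limits (\ref{low1}) and (\ref{low2}) can be brought arbitrarily close to $\int\kappa X'^2$ and $\int\kappa^{-1}$. Hence $\liminf L\mu_L\geq M(\theta)$.

\subsection{Local equilibrium}

We turn to the upper bound, and work along a sequence of sizes realizing $\limsup L\mu_L$. Choose $K$ with $\mu^K\geq\mu_L-L^{-2}$, and let $\psi$ be the maximizer in (\ref{minimax}). Then
\begin{equation}\label{start}
\mu_L-L^{-2}\leq\cK(\psi,U)-\cE(\psi)\qquad\text{for every }U .
\end{equation}
The choice $U=\theta\sum_x(x/L)n_x$ has $\nabla_bU=\theta/L$. By (\ref{act}) and (\ref{mom}), it gives $L\cK\leq C(1+(L\cE)^{1/3})$. Since $L\mu_L\geq-C$ by Sec.~\ref{lower}, we conclude that
\begin{equation}\label{apriori}
\cE(\psi)\leq C/L,\qquad\max_x\nu(n_x^{3/2})\leq C .
\end{equation}

Along a subsequence, the empirical measure $L^{-1}\sum_x\delta_{(x/L,n_x)}$ therefore converges in law under $\nu$ to a random measure $\dd x\,\varpi_x(k)$. We write $\bE$ for the expectation over this limit, and $\rho(x)=\sum_kk\varpi_x(k)$. The profile $\rho$ may well be random.

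A test function $\Phi(x,n)$ is a bounded function, piecewise Lipschitz in $x$ and Lipschitz in finitely many averages $L^{-1}\sum_yH(y/L)W(n_y)$. Here $H$ is Lipschitz, and either $W$ is bounded or $W(k)=k$. By (\ref{apriori}) these averages converge jointly with the empirical measure. We claim that for bounded local $f$
\begin{equation}\label{LE}
\frac1L\sum_x\nu\big[\Phi(x/L,n)f(\tau_xn)\big]\to\bE\int_0^1\Phi\,\langle f\rangle_{\rho(x)}\,\dd x .
\end{equation}

By (\ref{apriori}) it suffices to treat products $f=\prod_{i=1}^rf_i(n_i)$. Exchange the sites $x+i$ with distinct sites $y_i\in(x+r,x+\eta L]$. By (\ref{swap}), the expectation changes by $O(\sqrt\eta)+o(1)$. Average over the $y_i$, let $L\to\infty$, and then let $\eta\to0$. By Lebesgue differentiation we obtain (\ref{LE}), with the average of $f$ taken in the product measure with marginal $\varpi_x$.

To identify $\varpi_x$, fix $j$ and $k$. The sum of $\pi|\nabla_b\psi^2|$ over all $m$ with $(m_b,m_{b+1})=(j,k)$ is $O(\sqrt{\cE_b})$, and its average over $b$ tends to zero. Multiplying by test functions and passing to the limit gives, almost everywhere,
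\[
g(k+1)\,\varpi_x(j)\,\varpi_x(k+1)=g(j+1)\,\varpi_x(j+1)\,\varpi_x(k).
\]
So $\varpi_x=\pi_\zeta$ for some $\zeta\geq0$, which proves (\ref{LE}). By (\ref{apriori}), it also holds for $f=n_0$.

\subsection{Cost of a profile}

Call a test function smooth if it involves only $W(k)=k$, has bounded derivatives of all orders, and vanishes for $x$ near $0$ and $1$. Such a function changes by $O(1/L)$ when a particle is added, and by $O(1/L^2)$ under a bulk hop. Smooth test functions are dense in $L^2(\bE\int\dd x)$.

Take smooth test functions $\Phi_0,\Phi_1,\dots,\Phi_r$ and cycles $\xi_i$. Put $I=\Phi_0\varphi+\sum_{i\geq1}\Phi_i\xi_i$, and let $I_b(m)$ be its value at bond $b$. We claim that
\begin{equation}\label{pair}
\sum_{b,m}\pi\,I_b\nabla_b\psi^2=\sum_b\nu\big[\Phi_0(b/L,n)(n_{b+1}-n_b)\big]+o(1)\to-\bE\int\rho\,\partial_x\Phi_0\,\dd x .
\end{equation}
By (\ref{cyc}), the cycles contribute $O(L^{-1}\sum_b\sqrt{\cE_b})=o(1)$. For the term in $\Phi_0$, use (\ref{flow}) with $F=\Phi_0\psi^2$. Moving $\Phi_0$ out of the gradient produces two errors. One is again $O(L^{-1}\sum_b\sqrt{\cE_b})$, by (\ref{phi2}). The other is $O(L^{-2})\sum_{b,m}\pi\varphi\psi_b^2=O(1/L)$, by (\ref{phi}) and (\ref{apriori}). Summation by parts and (\ref{LE}) complete (\ref{pair}).

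Next we use the elementary inequality
\[
Lc_b(\nabla_b\psi)^2\geq I_b\nabla_b\psi^2-\frac{I_b^2}{2Lc_b}(\psi_b^2+\psi_{b+1}^2).
\]
The functions $g(m_0+1)I^2/c$ and $g(m_1+1)I^2/c$ are bounded, by (\ref{phi2}). So (\ref{LE}) applies to the last term, and
\begin{equation}\label{Dir0}
\liminf L\cE\geq-\bE\int\rho\,\partial_x\Phi_0\,\dd x-\bE\int\zeta\,\langle I^2/c\rangle\,\dd x .
\end{equation}

Take first no cycles. Since $\zeta\langle\varphi^2/c\rangle$ is bounded, (\ref{Dir0}) shows that $\Phi_0\mapsto\bE\int\rho\,\partial_x\Phi_0$ is bounded in $L^2$. Thus $\rho\in H^1$ almost surely, and $\bE\int\rho'^2<\infty$.

With its first term written as $\bE\int\Phi_0\rho'$, (\ref{Dir0}) now extends to all square integrable $\Phi_i$. Take $\Phi_0=\kappa\rho'/2\chi^2$ where $1/R\leq\rho\leq R$, and zero elsewhere. Partition $[1/R,R]$ into finitely many sets $A_i$, on each of which a cycle $\xi_i$ nearly achieves the second formula in (\ref{dual}). Take $\Phi_i=\Phi_0\one_{\rho\in A_i}$. Improving the accuracy and then letting $R\to\infty$ gives
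\begin{equation}\label{Dir}
\liminf L\cE(\psi)\geq\bE\int_{\rho>0}\kappa X'^2\,\dd x .
\end{equation}

The profile also has the right boundary values. Since $\cE_0\to0$, we have $\nu[\Phi\,(\one_{n_1=1}-\zeta_0\one_{n_1=0})]\to0$ for test functions independent of $x$. Exchange site $1$ with a site $y\leq\eta L$ and average over $y$. This gives
\[
\bE\Big[\Phi\ \frac1\eta\int_0^\eta\big(\varpi_y(1)-\zeta_0\varpi_y(0)\big)\dd y\Big]=O(\sqrt\eta).
\]
Now $\varpi_y(1)=\zeta(y)\varpi_y(0)$ and $\rho$ is continuous. Letting $\eta\to0$ yields $\rho(0)=\rho_0$ almost surely. In the same way $\rho(1)=\rho_1$.

\subsection{Upper bound}

Fix $M'>M(\theta)$ and take the function $T$ of (\ref{calib}). We turn it into a microscopic trial function. Let $H_j$, $0\leq j\leq k$, be the piecewise linear hat functions with nodes $j/k$. Set
\[
r_j(n)=\frac kL\sum_xH_j(x/L)n_x,\qquad
U^0=\theta\sum_xH_k(x/L)n_x+\frac Lk\sum_{j=1}^{k-1}\int_0^{r_j(n)}T(j/k,r)\,\dd r .
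\]
Put $T_j=T(j/k,r_j)$ for $0<j<k$, with $T_0=0$ and $T_k=\theta$. Let $G_k(x)=k(T_{j+1}-T_j)$ for $j/k<x<(j+1)/k$. This is a test function. With smooth test functions $\Phi_i$ and bounded local $f_i$, take
\[
U=U^0+\frac1L\sum_{x,i}\Phi_i(x/L,n)f_i(\tau_xn).
\]
Uniformly in $m$, we have $\nabla_bU=O(1/L)$ on all bonds, including the two end bonds. Except on $O(k)$ bonds,
\[
L\nabla_bU=G_k+\sum_i\Phi_i\,\Gamma_{f_i}\circ\tau_b+O(1/L).
\]

To evaluate $L\cK$, first restrict to $m_b,m_{b+1}\leq R$. By (\ref{act}) and (\ref{apriori}), the error tends to zero as $R\to\infty$, uniformly in $L$. On the restricted set, replacing $\psi_b\psi_{b+1}$ by $\psi_b^2$ costs $O(L^{-1}\sum_b\sqrt{\cE_b})$. Then (\ref{LE}) applies, and
\[
L\cK(\psi,U)\to\bE\int\zeta\,\Big\langle c\,\Big(G_k+\sum_i\Phi_i\Gamma_{f_i}\Big)^2\Big\rangle\,\dd x .
\]
Because $\zeta\langle c\rangle\leq\rho$ is integrable, we may pass to bounded measurable $\Phi_i$. Take $\Phi_i=G_k\one_{\rho\in A_i}$, where the $A_i$ partition a large compact range of positive densities and $f_i$ nearly achieves (\ref{kappa}) on $A_i$. Together with (\ref{start}) and (\ref{Dir}), this gives, for every $k$,
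\begin{equation}\label{up}
\limsup L\mu_L\leq\bE\int\kappa\,G_k^2\,\dd x-\bE\int_{\rho>0}\kappa X'^2\,\dd x .
\end{equation}

It remains to let $k\to\infty$. At interior points where $\rho$ is differentiable, $r_j\to\rho(x)$ and $k(r_{j+1}-r_j)\to\rho'(x)$. Hence $\limsup_k|G_k|\leq\bar T'$ almost everywhere.

For domination, let $o_k$ be the oscillation of $\rho$ within distance $2/k$ of $x$. Since $T$ is bounded and Lipschitz, $|G_k|\leq Ck\min(1,k^{-1}+o_k)$. In the two end cells this uses the boundary values of $\rho$. Since $T$ is constant at large density, $G_k(x)=0$ unless $\rho(x)\leq C+o_k$. With $\kappa\leq\rho$ we obtain
\[
\kappa\,G_k^2\leq C(1+k^2o_k^2)\leq C\Big(1+k\int_{|y-x|\leq2/k}\rho'(y)^2\,\dd y\Big).
\]
The right side converges in $L^1(\bE\int\dd x)$, so it is uniformly integrable. By Fatou's lemma, (\ref{up}) and (\ref{calib}),
\[
\limsup L\mu_L\leq\bE\int_{\rho>0}\kappa\,(\bar T'^2-X'^2)\,\dd x\leq M' .
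\]
Letting $M'$ decrease to $M(\theta)$ proves Theorem \ref{T1}.

\section{Dynamical phase transitions}\label{DPT}

\subsection{Large currents}

Assume that $\kappa$ is unbounded. Let $J_0^2$ be its supremum over $X\leq\max(X_0,X_1)$, which is finite by (\ref{bounds}). For $J>J_0$, let $Y(J)$ be the smallest $X$ with $\kappa(X)=J^2$, and set
\[
B(J)=\int^{*}\sqrt{J^2-\kappa(X)}\,\dd X,\qquad\int^{*}=\int_{X_0}^{Y(J)}+\int_{X_1}^{Y(J)} .
\]
The function $B$ is increasing and left continuous, and $B(J)/J\to\infty$. We show that for large $s$
\begin{equation}\label{Theta}
\Theta(s)=\min_{J>J_0}\frac{s+B(J)}J .
\end{equation}
The properties of $B$ imply that, for large $s$, the minimum is attained and is less than $s/J_0$.

Consider a curve on which the maximum of $\kappa$ is $J^2$. Its line element is at least $\sqrt{1-\kappa/J^2}\,|\dd X|+s|\dd x|/J$. Its length is therefore at least $s/J_0$ if $J\leq J_0$, and at least $(s+B(J))/J$ otherwise. This proves one inequality in (\ref{Theta}).

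For the other, let $J$ be a minimizer. For $J_0<J'<J$, minimality gives
\[
\frac{s+B(J)}J\geq\frac{B(J)-B(J')}{J-J'}\geq\int^{*}\frac{\sqrt{J^2-\kappa}-\sqrt{(J'^2-\kappa)_+}}{J-J'}\,\dd X .
\]
As $J'\to J$, Fatou's lemma bounds the left side below by $\int^*J\,\dd X/\sqrt{J^2-\kappa}$. Equivalently,
\[
s\geq\int^*\frac{\kappa\,\dd X}{\sqrt{J^2-\kappa}} .
\]
We can therefore go from $X_0$ up to $Y(J)$ and down to $X_1$ with $s\,\dd x=\kappa|\dd X|/\sqrt{J^2-\kappa}$, staying at $Y(J)$ for the rest of the unit interval. This curve has length $(s+B(J))/J$, which proves (\ref{Theta}).

Combining (\ref{Theta}) with (\ref{MTheta}), we find for all large $\theta$
\begin{equation}\label{Leg}
\sqrt{M(\theta)}=\max_{J>J_0}\,[J\theta-B(J)] .
\end{equation}

Suppose now that $\kappa$ has a dip at $X$, meaning that $\kappa(X)<J_*^2:=\max_{Y\leq X}\kappa(Y)$, with $J_*>J_0$. Then $Y(J_*)<X<Y(J)$ for all $J>J_*$, and $B$ jumps:
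\[
B(J_*+0)-B(J_*)\geq2\int_{Y(J_*)}^X\sqrt{J_*^2-\kappa(Y)}\,\dd Y>0 .
\]
If $M$ were differentiable on a half line, the maximizer $J(\theta)$ in (\ref{Leg}) would be the derivative of the convex function $\sqrt M$. It would be continuous and nondecreasing, and would tend to infinity. Also $B(J(\theta))=J(\theta)\theta-\sqrt M$ would be continuous. Then $B$ could have no jump at large $J$. We conclude that {\em if $\kappa$ is unbounded and has dips at arbitrarily large $X$, then $M$ is not differentiable at arbitrarily large $\theta$.}

\subsection{Pair and triplet repulsion}

We verify this condition whenever one can take $d_*=6$ in (\ref{conv}). For pair repulsion $d(j)=2\eps j$, so this means $\eps\geq3$. If $P\geq3$ then $d(j)/j\to\infty$, and there is no restriction on the couplings. With $d_*=6$ we have $A_*<1.001$. Below, $k$ is large.

Near half integer filling, take $\zeta=g(k+1)$. Then $\pi_\zeta(k)=\pi_\zeta(k+1)\leq\frac12$, and the weights fall by a factor of at least $\ee^{6}$ at each step away from these two values. Hence
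\[
\chi=\tfrac12\langle(n_0-n_1)^2\rangle\geq\tfrac14,\qquad{\rm Prob}(|n_0-n_1|\geq2)\leq\frac{2\ee^{-6}}{1-\ee^{-6}}<0.005 .
\]
By (\ref{phi}), the term of $\zeta\langle\varphi^2/c\rangle$ with $(m_0,m_1)=(j,l)$ and $j\geq\max(l,j_*)$ is at most
\[
A_*^2\,\pi_\zeta(j+1)\pi_\zeta(l)\,\frac{(1+j-l)^2\ee^{-3(j-l)}}{j+1}.
\]
Because the tails are geometric, we may replace $j+1$ by $k$ in the denominator and discard $j<j_*$, with total error $o(1/k)$. On the diagonal,
\[
\sum_j\pi_\zeta(j+1)\pi_\zeta(j)\leq{\rm Prob}(n_0\text{ even})\,{\rm Prob}(n_0\text{ odd})\leq\tfrac14 .
\]
Off the diagonal, $(1+j-l)^2\ee^{-3(j-l)}<0.2$, and the weights of both orderings add up to ${\rm Prob}(|n_0-n_1|\geq2)$. Thus $\zeta\langle\varphi^2/c\rangle<0.26/k$. Taking $\xi=0$ in (\ref{dual}) gives
\begin{equation}\label{peak}
\kappa\geq\frac{k}{16\times0.26}>0.24\,k\qquad\text{at }\zeta=g(k+1).
\end{equation}

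Near the next integer filling, take $\zeta=\sqrt{g(k+1)g(k+2)}$. Then $\pi_\zeta(k+1\pm r)\leq\ee^{-3r}$, and (\ref{bounds}) gives
\begin{equation}\label{dip}
\kappa\leq\Big(\frac{4\ee^{-3}}{(1-\ee^{-3})^2}+o(1)\Big)k<0.23\,k .
\end{equation}
So $\kappa$ is unbounded and has a dip near every large integer filling. We have proved the following.

\begin{theorem}\label{T2}
Consider pair repulsion with $\eps\geq3$, or any interaction (\ref{h}) with $P\geq3$, such as triplet repulsion with any $\eps>0$. For all positive boundary rates, $\lim_LL\mu_L(\lambda)$ is given by (\ref{Leg}) at large $\lambda$, and it fails to be differentiable along a sequence of values of $\lambda$ tending to $+\infty$. By symmetry, the same happens along a sequence tending to $-\infty$.
\end{theorem}

At each of these points the typical current $M'(\theta)$ of the biased ensemble jumps, so the transition is of first order. The condition $D\sigma''\leq D'\sigma'$ expresses concavity of $\sigma$ as a function of $\int D\,\dd\rho$. By (\ref{peak}) and (\ref{dip}) it fails for these gases, and yet Theorem \ref{T1} applies to them.

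\section{Final remarks}

The agreement with the additivity principle, found in \cite{vWR} to first order in the coupling, holds at every coupling. The mobility that enters is the Green--Kubo one, and the limit depends on the boundary rates only through the two fugacities. The result concerns the generating function. Its Legendre transform is the convex envelope of the Bodineau--Derrida rate function, and under the assumptions of Theorem \ref{T2} this envelope has infinitely many straight segments.

Several questions remain. First, the threshold $\eps\geq3$ comes from simple trial functions, and we do not know whether the transitions persist for all pair couplings. Second, convexity of $h$ was used in the two-site estimates and in (\ref{gap}), so the competing interactions of \cite{vWR}, with an attractive pair term, are not covered. Third, we have not treated the other quantity computed in \cite{vWR}, the effective free energy of a density profile. It involves a relaxation path and does not reduce to the eigenvalue problem (\ref{minimax}).

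\end{document}
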